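# Power of Heteroscedasticity Tests and Other Nonparametric Tests: A Gaussian Equivalence in Every Dimension and at Every Smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Cam's equivalence with Gaussian white noise needs smoothness above half the dimension, so the best power of a multivariate test has had to be found model by model. This paper shows that tests do not need this condition. For any family of densities within relative distance $o(1)$ of a fixed density, an i.i.d. sample and a white noise model have the same attainable power functions, up to a uniform error $o(1)$ and a factor $1+o(1)$ in the sample size. Nothing is assumed about dimension, smoothness or entropy. It follows that testing heteroscedasticity, with unknown design density and mean function and with errors specified only through moments, has the same minimax power as a Gaussian problem with three drift functions. Le Cam's equivalence is shown to fail here even for a single-index variance function. An exact detection boundary in diverging dimension is derived as an application.

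## 1 Introduction

Standard errors, prediction intervals and efficient estimates all depend on whether the conditional variance of the response is constant. Consider the regression model
$$Y=g(X)+V(X)^{1/2}\xi,\qquad E(\xi|X)=0,\quad E(\xi^2|X)=1,\tag{1.1}$$
where $X\in\mathbb R^p$ has density $r$. The hypotheses are
$$H_0: V\text{ is constant}\qquad\text{against}\qquad H_1: V\text{ is not constant}.\tag{1.2}$$
Dette and Munk (1998) and Zheng (2009) built tests by local comparison of the observations, and Zhu, Fujikoshi and Naito (2001) used an empirical process. Feng and Song (2026) allowed the higher moments of $\xi$ to depend on $X$. Kotekal and Kundu (2023) found minimax rates for a one-dimensional fixed design. To counter the loss of power as $p$ grows, Zhu et al. (2015) worked with the multi-index model
$$Y=g_1(B_1^\top X)+V_1(B_2^\top X)^{1/2}\xi,\tag{1.3}$$
where $B_1$ and $B_2$ have $q_1$ and $q_2$ columns. They proposed a test designed to behave as in dimension $q_1$.

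Behind this work lies a question about all tests: which power functions can be attained, and how do the covariates restrict them? In the Gaussian white noise model such questions often have exact answers (Ermakov 1990; Ingster and Suslina 2003). The general tool for transferring them is Le Cam's asymptotic equivalence.

Brown and Low (1996) and Nussbaum (1996) established this equivalence for regression and density estimation on an interval, when the smoothness $s$ exceeds $1/2$. Grama and Nussbaum (1998) covered exponential families, including a Gaussian variance function. Reiß (2008) treated a Gaussian regression mean in dimension $p$ under $s>p/2$, and Ray and Schmidt-Hieber (2018) quantified the distance in dimension one. The smoothness condition is necessary: Brown and Zhang (1998) showed that equivalence fails at $s=1/2$. Sharp multivariate testing results have therefore required separate proofs, as in Ingster and Sapatinas (2009).

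This paper removes the smoothness barrier for all testing problems at once. The results are as follows.

1. For any family of densities with $|f-1|\le\eta$, every test in the white noise model with drift $f$ is matched by a test based on an i.i.d. sample, and conversely. The two power functions are uniformly close over the whole family. The error, and the relative change of sample size, are $O(\eta^{1/2}+n^{-1/3})$ with an absolute constant.
2. The same holds for decisions with $k$ possible actions when $\eta\log k\to0$, and this condition cannot be weakened.
3. Problem (1.2) has the same minimax power as an explicit Gaussian problem, for arbitrary hypotheses on $(r,g,V)$. Only a uniformly consistent pilot estimate is needed, so any positive Hölder smoothness suffices in any fixed dimension.
4. The index structure (1.3) does not rescue Le Cam's equivalence. It fails for $s<p/2$ even with a single index.

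The proof trades observations for Gaussian information continuously, and shows that the exchange rate stays near one. Several ingredients come from information theory.

- Comparing channels by the value of one further observation underlies the "less noisy" ordering (Polyanskiy and Wu 2017; Makur and Polyanskiy 2018). That ordering controls mutual information and $\chi^2$ divergence, but not the exact power of a test.
- The derivative formulas used below are relatives of those of Guo, Shamai and Verdú (2005, 2008).
- Lindeberg arguments give Gaussian universality of mutual information in matrix models (Krzakala, Xu and Zdeborová 2016; Deshpande, Abbe and Montanari 2017). Their errors are additive and accumulate over the observations.

Kunisky (2025) proved universality for a restricted class of statistics, and Teh and Polyanskiy (2023) compared scalar Poisson and Gaussian channels. The new step here is a purely multiplicative comparison for the value of a smoothed decision problem. It leaves no remainder to be summed over the sample.

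Section 2 constructs the Gaussian experiments and recalls how experiments are compared. Section 3 states the results and Section 4 gives examples. Section 5 discusses limitations. Regularity conditions and proofs are collected in the Appendix.

## 2 Construction of the Gaussian experiments

### 2.1 Basic construction

Let $(m_\theta)$ be a family in a Hilbert space. The *Gaussian shift with drift $m_\theta$ and information $t$* consists of observing
$$Z(\psi)=\langle m_\theta,\psi\rangle+t^{-1/2}W(\psi)\quad\text{for all }\psi,$$
where $W$ is an isonormal Gaussian process. Two shifts with the same $t$ and the same distances $\|m_\theta-m_{\theta'}\|$ have the same likelihood ratio processes, and we identify them. The information can always be lowered by adding noise.

Let $\mu$ be a probability measure on any measurable space, and let $\mathcal F$ be a set of densities with respect to $\mu$. Write $\mathcal E_n$ for the experiment of $n$ independent observations from $f\in\mathcal F$. Write $\mathcal G_t$ for the Gaussian shift with drift $f\in L^2(\mu)$ and information $t$.

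**Remark 2.1.** The classical drift is $2\sqrt f$. Since $|(f-1)-2(\sqrt f-1)|\le(f-1)^2$, the two choices agree asymptotically when $\|f-1\|_4=o(n^{-1/4})$ uniformly. The proofs below use that the drift is linear in $f$, and need no such rate.

### 2.2 A review on the comparison of experiments

Let $\mathcal E$ and $\mathcal G$ have the same parameter set. Define $\Delta_k(\mathcal E,\mathcal G)$ as the infimum of all $\delta$ with the following property. For every randomized rule with $k$ actions in $\mathcal G$, there is a rule in $\mathcal E$ whose action has a distribution within total variation $\delta$ of the first, under every parameter. This is the $k$-decision deficiency of Torgersen (1970), up to normalization.

For $k=2$ it says that every test in $\mathcal G$ is matched by a test in $\mathcal E$ with uniformly close power function. Le Cam's deficiency is at least $\sup_k\Delta_k$.

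A *finite decision problem* consists of a prior on finitely many parameters $\theta_j$ and gains $G_{ja}\in[0,1]$ for the actions $a=1,\dots,k$. Let $\mathcal V(\mathcal E)$ be the largest expected gain attainable in $\mathcal E$. The following duality is classical; a proof is included in the Appendix.

**Lemma 2.1.** *If $\mathcal E$ is dominated, then $\Delta_k(\mathcal E,\mathcal G)=\sup\{\mathcal V(\mathcal G)-\mathcal V(\mathcal E)\}$, where the supremum is over finite decision problems with $k$ actions. The infimum defining $\Delta_k$ is attained.*

### 2.3 The experiment for heteroscedasticity

In model (1.1) put $\theta=(r,g,V)$. Fix a centre $\theta_0=(r_0,g_0,V_0)$ with design law $\mu_0$, and set
$$r_*=r/r_0,\qquad g_*=(g-g_0)/V_0^{1/2},\qquad V_*=V/V_0.$$
Let $\mathcal N_\eta(\theta_0)$ contain the parameters whose design law is absolutely continuous with respect to $\mu_0$ and for which $|r_*-1|$, $|g_*|$ and $|V_*-1|$ are at most $\eta$, $\mu_0$-almost everywhere.

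The errors are described by Condition A4 in the Appendix. It requires a bounded sixth moment, and conditional third and fourth moments close to given constants $\gamma_3,\gamma_4$. Write $\mathcal P_\eta(\theta)$ for the laws of $(X,Y)$ with parameter $\theta$ that satisfy it. Define
$$m_\theta=r_*\begin{pmatrix}1\\ g_*\\ g_*^2+V_*-1\end{pmatrix},\qquad
\Sigma=\begin{pmatrix}1&0&0\\0&1&\gamma_3\\0&\gamma_3&\gamma_4-1\end{pmatrix}.\tag{2.1}$$
Let $\mathcal H_t(\theta_0)$ be the Gaussian shift with drift $\Sigma^{-1/2}m_\theta\in L^2(\mu_0;\mathbb R^3)$ and information $t$.

**Remark 2.2.** The variance enters (2.1) only together with $r_*$ and $g_*^2$. A rough mean or design density can therefore conceal it. This agrees with the effects found by Kotekal and Kundu (2023) and Aronow and Lopatto (2026).

## 3 Asymptotic properties

### 3.1 Equivalence for tests

The main theorem is a finite-sample statement, so $\mu$, $\mathcal F$ and the sample space may all depend on $n$.

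**Theorem 3.1.** *Suppose that $|f-1|\le\eta$ for all $f\in\mathcal F$. Let $k\ge2$ and $\sqrt{\eta\log k}\le\epsilon\le1/3$. Then, for every $n$,*
$$\max\big\{\Delta_k(\mathcal E_n,\mathcal G_{ne^{-4\epsilon}}),\ \Delta_k(\mathcal G_{ne^{4\epsilon}},\mathcal E_n)\big\}\le\epsilon+e^{-n\epsilon^2/3}.$$

Take $k=2$ and $\epsilon=\max(\eta^{1/2},n^{-1/3})$ to obtain the first result announced in Section 1. The factor $e^{\pm4\epsilon}$ only multiplies all Gaussian signals by $1+o(1)$. It leaves unchanged any detection constant or limiting power that is stable under such a rescaling.

For squared loss the action space needs no restriction. This case is a continuous-time form of the less noisy comparison mentioned above.

**Theorem 3.2.** *Suppose that $|f-1|\le\eta<1$ on $\mathcal F$. Let $T$ map $\mathcal F$ onto a set of diameter $L$ in a separable Hilbert space, and let $R$ denote the minimax mean squared error for estimating $T(f)$. For $0<\epsilon\le1$,*
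$$R(\mathcal G_{ne^{\epsilon}/(1-\eta)})-L^2e^{-n\epsilon^2/3}\le R(\mathcal E_n)\le R(\mathcal G_{ne^{-\epsilon}/(1+\eta)})+L^2e^{-n\epsilon^2/3}.$$

One direction of Theorem 3.1 needs only moments. Let $(X,Y)$ have density $f_P$ with respect to $\mu\otimes\nu$, where $P$ ranges over a family $\mathcal P$. For a known function $U(x,y)\in\mathbb R^d$, put
$$m_P(x)=\int U(x,y)f_P(x,y)\,\nu(dy).$$
Let $\mathcal M_t$ be the Gaussian shift with drift $m_P\in L^2(\mu;\mathbb R^d)$ and information $t$.

**Theorem 3.3.** *Under Conditions A1–A3 in the Appendix, if $(M\eta)^{1/5}\le\epsilon\le1/10$, then*
$$\Delta_2(\mathcal E_n,\mathcal M_{(1-8\epsilon)n})\le\epsilon+e^{-n\epsilon^2/3}.$$

### 3.2 Power study

We now return to heteroscedasticity.

**Theorem 3.4.** *There is a constant $C$, depending only on $\varphi_0$ and $M_6$ in Condition A4, such that the following holds for every centre $\theta_0$ whenever $\epsilon=C(\eta^{1/10}+n^{-1/3})<1$.*

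*(I) For every test $\phi$ in $\mathcal H_{(1-\epsilon)n}(\theta_0)$ there is a test $\phi'$ based on $n$ observations such that*
$$|E_P\phi'-E_\theta\phi|\le\epsilon\quad\text{for all }\theta\in\mathcal N_\eta(\theta_0)\text{ and all }P\in\mathcal P_\eta(\theta).$$

*(II) There are laws $P_\theta\in\mathcal P_\eta(\theta)$ with the following property. For every test $\phi'$ based on $n$ observations there is a test $\phi$ in $\mathcal H_{(1+\epsilon)n}(\theta_0)$ such that*
$$|E_{P_\theta}\phi'-E_\theta\phi|\le\epsilon\quad\text{for all }\theta\in\mathcal N_\eta(\theta_0).$$

A pilot estimate makes this statement global. Let $\eta=\eta_n\to0$, and let $\Theta_0$ and $\Theta_1$ be arbitrary parameter sets, which may depend on $n$. Let $\beta_n(\alpha)$ be the minimax type II error at level $\alpha$ for testing $\Theta_0$ against $\Theta_1$, over all laws in $\mathcal P_\eta(\theta)$.

Define the same quantity in $\mathcal H_t(\theta_0)$, with both hypotheses intersected with $\mathcal N_\eta(\theta_0)$, and take it to be zero if either intersection is empty. Let $\beta_t^*(\alpha)$ be its supremum over $\theta_0$.

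**Corollary 3.1.** *Under Conditions A4 and A5, there is a sequence $\epsilon_n\to0$ such that, for each $\alpha\in(0,1)$ and all large $n$,*
$$\beta^*_{(1+\epsilon_n)n}(\alpha+\epsilon_n)-\epsilon_n\ \le\ \beta_n(\alpha)\ \le\ \beta^*_{(1-\epsilon_n)n}(\alpha-\epsilon_n)+\epsilon_n .$$

**Remark 3.1.** The covariates thus affect the optimal power only through the $L^2$ distances between the functions (2.1). Their number, and an index structure such as (1.3), matter only insofar as they change these distances.

### 3.3 Limits of the equivalence

The first part of the next theorem shows that the range of $k$ in Theorem 3.1 is optimal. The second shows that Theorem 3.4 cannot be upgraded to equivalence in Le Cam's sense.

**Theorem 3.5.** *(I) For every $c>0$ there is $b>0$ such that, for all small $\eta$, one can find $n\ge1/\eta$, $k\le e^{c/\eta}$ and a family with $|f-1|\le\eta$ for which $\Delta_k(\mathcal G_{2n},\mathcal E_n)\ge b/4$.*

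*(II) Let $0<s<p/2$, and let $\theta_0$ have the uniform design on $[0,1]^p$, $g_0=0$ and $V_0=1$. There are $\eta_n\to0$ and finite sets of parameters in $\mathcal N_{\eta_n}(\theta_0)$ with $r=r_0$, $g=0$ and $V(x)=V_1(b^\top x)$, $|b|=1$, where the $s$-Hölder norm of $V_1-1$ tends to zero uniformly, such that*
$$\liminf_{n\to\infty}\ \sup_k\Delta_k\big(\mathcal H_{Cn}(\theta_0),\mathcal E_n\big)\ge1/2 .$$
*This holds for every constant $C$ and every choice of laws in $\mathcal P_{\eta_n}(\theta)$.*

## 4 Examples

**Example 1 (index models of any smoothness).** Let $r$, $g$ and $V$ lie in $s$-Hölder balls on $[0,1]^p$ for some $s>0$, with $r$ and $V$ bounded away from zero. Any constraints of the form (1.3) may be added. Then Condition A5 holds with $\eta_n=1/\log n$.

To see this, divide the cube into $K\asymp n^{1/8}$ congruent cubes. From $\lfloor\sqrt n\rfloor$ observations form the histogram estimates of $r$, $rg$ and $r(g^2+V)$. Their bias is $O(K^{-(s\wedge1)/p})$, and their variance in each cell is $O(K/\sqrt n)$. By Chebyshev's inequality and a union bound, the largest random error is $O_p(n^{-1/8})$, uniformly over the class. Solve for $(r,g,V)$ and round the estimates of $g$ and $V$ to rational values.

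Corollary 3.1 therefore applies for all $p$, $q_1$, $q_2$ and $s$.

**Example 2 (independent errors).** Suppose that $\xi$ is independent of $X$, with a standardized Student density $\varphi$. Relative to the law at the centre, the density of $X$ and $(Y-g_0(X))/V_0(X)^{1/2}$ is
$$f_\theta(x,y)=r_*V_*^{-1/2}\,\varphi\big((y-g_*)/V_*^{1/2}\big)/\varphi(y).$$
Both $\varphi'/\varphi$ and $y\varphi'/\varphi$ are bounded, so $|f_\theta-1|\le C\eta$ on $\mathcal N_\eta(\theta_0)$ for small $\eta$. Both directions of Theorem 3.1 then hold for this location-scale model itself, with drift $f_\theta$.

**Example 3 (an unknown index in diverging dimension).** Let $X\sim N(0,I_p)$ and $g=0$. Let $h_\ell$ be the Hermite polynomial of degree $\ell$ with unit variance, and put $h(z)=h_\ell(z)I(|z|\le3\sqrt{\log n})$. We test
$$V=1\qquad\text{against}\qquad V(x)=1+\rho\,h(b^\top x)\ \text{ for some unit vector } b.$$
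The errors satisfy Condition A4 with $\eta=\rho\|h\|_\infty$. Define
$$\tau^2=\gamma_4-1-\gamma_3^2,\qquad \lambda_\ell=\sup\{\lambda:\lambda^2y^\ell+y+\log(1-y)\le0\text{ for all }0\le y<1\}.$$

**Corollary 4.1.** *Let $\ell=2$, or let $\ell\ge6$ be even. Suppose that $p\to\infty$, $p(\log n)^\ell=o(n)$ and $n\rho^2=\lambda^2\tau^2p$ for a fixed $\lambda>0$. The minimax sum of the two error probabilities tends to zero if $\lambda>\lambda_\ell$, and does not if $\lambda<\lambda_\ell$. In the latter case it tends to one when $\ell\ge6$.*

For a quadratic variance function, $\lambda_2^2=1/2$. With normal skewness and kurtosis the boundary is then exactly $n\rho^2=p$.

## 5 Discussions

For tests, the Gaussian white noise model describes an i.i.d. sample without any smoothness condition. What breaks down below smoothness $p/2$ is the comparison for decisions with very many actions. Since Theorem 3.3 applies to any finite list of conditional moments, it also covers specification tests for the mean and significance tests.

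The results have three limitations. First, the matching test comes from a minimax argument, and no efficient algorithm for it is claimed. Second, the sample size changes by a factor $1+o(1)$, so the power inside a detection window narrower than this is not determined. Third, the parameters must be localized in the uniform norm, and Theorem 3.4 takes the skewness and kurtosis as approximately known. An explicit construction of the matching test would be the most useful next step.

## 6 Appendix

### 6.1 Regularity conditions

In A1–A3, $\mu$ is a probability measure and $\nu$ is $\sigma$-finite. The bounds hold for all $P,P'\in\mathcal P$ and $\mu$-almost all $x$.

- **A1.** $m_P\in L^2(\mu;\mathbb R^d)$ and $|m_P(x)-m_{P'}(x)|\le\eta$.
- **A2.** $\int UU^\top f_P\,d\nu\preceq(1+\eta)I_d$.
- **A3.** $\int|U|^3f_P\,d\nu\le M$, where $M\ge1$.
- **A4.** Fix a compactly supported density $\varphi_0$ with mean $0$, variance $1$, and third and fourth moments $\gamma_3,\gamma_4$. Fix $M_6>\int y^6\varphi_0(y)dy$. The conditional law of $Y$ given $X$ has a Lebesgue density, and
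$$|E(\xi^j|X)-\gamma_j|\le\eta^{1/2}\quad(j=3,4),\qquad E(\xi^6|X)\le M_6 .$$
- **A5.** There is an estimate $\hat\theta$, based on $n'=o(n)$ observations and taking countably many values, such that $P\{\theta\in\mathcal N_{\eta_n}(\hat\theta)\}\to1$ uniformly over $\theta\in\Theta_0\cup\Theta_1$ and $P\in\mathcal P_{\eta_n}(\theta)$.

**Remark 6.1.** The density $\varphi_0$ only serves to fix the moments; the errors need not be bounded. For instance, normal errors satisfy A4 for a suitable $\varphi_0$ and $M_6$. The matrix $\Sigma$ is positive definite because $\varphi_0$ is a density.

### 6.2 Proofs of the theorems

**Proof of Lemma 2.1.** Let $\delta$ be the supremum in the statement. Action distributions within total variation $\delta'$ give expected gains within $\delta'$, so $\Delta_k\ge\delta$.

Conversely, fix a rule in $\mathcal G$ with action distributions $q_\theta$. The rules in $\mathcal E$ form a convex, weak-$*$ compact subset of $(L^\infty)^k$. On this set each action distribution $p_\theta$ is affine and continuous. For finitely many parameters,
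$$\max_j\mathrm{TV}(p_{\theta_j},q_{\theta_j})=\max_b\sum_{j,a}b_{ja}\{q_{\theta_j}(a)-p_{\theta_j}(a)\}.$$
Here $b$ ranges over the compact convex set of arrays with $0\le b_{ja}\le\pi_j$ for some probability vector $\pi$.

Write $b_{ja}=\pi_jG_{ja}$. By the minimax theorem, some rule in $\mathcal E$ makes the left side at most $\delta$. The closed sets $\{\mathrm{TV}(p_\theta,q_\theta)\le\delta\}$ thus have the finite intersection property, and compactness gives a rule lying in all of them. $\Box$

The remaining comparisons rest on one lemma. Consider a prior on finitely many parameters $j$, with sampling densities $f_j$, drifts $m_j$ and vectors $G_j\in\mathbb R^k$. Let $\Psi$ be a smooth convex function on $\mathbb R^k$. For a probability vector $\pi$ define
$$v=\sum_j\pi_jG_j,\qquad \bar f=\sum_j\pi_jf_j,\qquad \bar m=\sum_j\pi_jm_j,$$
$$c_a=\sum_j\pi_jG_{ja}(m_j-\bar m),\qquad J(z)=\sum_j\pi_jG_j\Big\{\frac{f_j(z)}{\bar f(z)}-1\Big\}.$$
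Thus $J(z)$ is the change in $v$ when $\pi$ is updated by one observation $z$. Put $D(J)=\Psi(v+J)-\Psi(v)-\nabla\Psi(v)^\top J$, and
$$S(\pi)=\int D(J(z))\bar f(z)\,dz,\qquad I(\pi)=\frac12\sum_{a,b}\partial_{ab}\Psi(v)\langle c_a,c_b\rangle,$$
where $dz$ is the dominating measure.

Finally, let $F_i(t)=E\Psi(v)$, where $\pi$ is the posterior given $i$ observations together with a conditionally independent Gaussian shift of information $t$.

**Lemma 6.1.** *Let $N$ be Poisson with mean $u$, and let $\gamma>0$. If $S(\pi)\ge\gamma I(\pi)$ for all $\pi$, then $EF_N(0)\ge F_0(\gamma u)$. If $S(\pi)\le\gamma I(\pi)$ for all $\pi$, then $EF_N(0)\le F_0(\gamma u)$.*

**Proof.** Given the data, a further observation has density $\bar f$, and $\int J\bar f\,dz=0$. Hence
$$F_{i+1}(t)-F_i(t)=E\,S(\pi).\tag{6.1}$$

Project the Gaussian shift onto the finite-dimensional span of the $m_j$. It can then be realized as the path $tm_j+W_t$, where $W$ is a standard Brownian motion and the endpoint is sufficient. Conditionally on the $i$ observations, the posterior solves the filtering equation
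$$d\pi_j=\pi_j\langle m_j-\bar m,d\widetilde W_t\rangle,$$
where the innovation process $\widetilde W$ is a Brownian motion (Liptser and Shiryaev 2001, Chapter 9). Therefore $dv_a=\langle c_a,d\widetilde W_t\rangle$. All coefficients are bounded and continuous, so Itô's formula gives
$$F_i'(t)=E\,I(\pi).\tag{6.2}$$
The posterior in (6.2) is the same as in (6.1).

Set $F(u,t)=\sum_{i\ge0}e^{-u}u^iF_i(t)/i!$. The $F_i$ and $F_i'$ are continuous and uniformly bounded, so $F$ is continuously differentiable, and
$$\partial_uF-\gamma\,\partial_tF=\sum_{i\ge0}e^{-u}\frac{u^i}{i!}\{F_{i+1}(t)-F_i(t)-\gamma F_i'(t)\}.$$
By (6.1) and (6.2), the right side is nonnegative under the first assumption and nonpositive under the second. Hence $y\mapsto F(yu,(1-y)\gamma u)$ is monotone on $[0,1]$. Its endpoint values are $F_0(\gamma u)$ and $EF_N(0)$. $\Box$

Let $N_-$ and $N_+$ be Poisson with means $ne^{-\epsilon}$ and $ne^{\epsilon}$, where $0<\epsilon\le1$. Chernoff's bound gives
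$$P(N_->n)\le e^{-n\epsilon^2/3},\qquad P(N_+<n)\le e^{-n\epsilon^2/3}.\tag{6.3}$$

**Proof of Theorem 3.1.** Fix a finite decision problem with $k$ actions. Its value in any experiment is $E\max_av_a$. Take
$$\Psi(v)=\kappa^{-1}\log\sum_ae^{\kappa v_a},\qquad \kappa=(\log k)/\epsilon,$$
so that
$$\max_av_a\le\Psi(v)\le\max_av_a+\epsilon.\tag{6.4}$$
Write $w=\nabla\Psi(v)$, a probability vector with $w_a\propto e^{\kappa v_a}$. The Hessian of $\Psi$ at $v$ is the quadratic form
$$x\mapsto\kappa\,\mathrm{Var}_w(x)=\kappa\min_b\sum_aw_a(x_a-b)^2.$$

Here $m_j=f_j$. Hence $J(z)=c(z)/\bar f(z)$ and
$$I(\pi)=\frac\kappa2\int\mathrm{Var}_w(c(z))\,\mu(dz).$$
The number $c_a(z)$ is the covariance of a variable in $[0,1]$ with a variable in $[1-\eta,1+\eta]$, so $|c_a(z)|\le\eta/2$. The assumptions give $\eta\le\epsilon^2/\log2\le1/2$. Therefore $|J_a(z)|\le\eta$.

It follows that, along the segment from $v$ to $v+J$, every weight stays within a factor $e^{\pm2\kappa\eta}$ of $w_a$. By the minimum formula above, so does the variance of $J$. This stability of the Hessian is the property exploited by Bach (2010). Taylor's formula now yields
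$$e^{-2\kappa\eta}\,\frac\kappa2\mathrm{Var}_w(J)\le D(J)\le e^{2\kappa\eta}\,\frac\kappa2\mathrm{Var}_w(J).$$

Multiply by $\bar f$ and integrate. We have $\bar f\,\mathrm{Var}_w(J)=\mathrm{Var}_w(c)/\bar f$ and $e^{-2\eta}\le\bar f\le e^{2\eta}$. Also $2\kappa\eta\le2\epsilon$ and $2\eta\le\epsilon$. Consequently
$$e^{-3\epsilon}I(\pi)\le S(\pi)\le e^{3\epsilon}I(\pi)\quad\text{for every }\pi.\tag{6.5}$$

The values $\mathcal V(\mathcal E_i)$ lie in $[0,1]$ and are nondecreasing in $i$. By Lemma 6.1, (6.4) and (6.5),
$$\mathcal V(\mathcal G_{ne^{-4\epsilon}})\le F_0(ne^{-4\epsilon})\le EF_{N_-}(0)\le\mathcal V(\mathcal E_n)+P(N_->n)+\epsilon,$$
$$\mathcal V(\mathcal E_n)-P(N_+<n)\le EF_{N_+}(0)\le F_0(ne^{4\epsilon})\le\mathcal V(\mathcal G_{ne^{4\epsilon}})+\epsilon.$$
Both experiments are dominated, the Gaussian one by the law with zero drift. Lemma 2.1 and (6.3) complete the proof. $\Box$

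**Proof of Theorem 3.2.** For a finite prior take $G_j=T(f_j)$, in coordinates on the span of these vectors, and take $\Psi(v)=|v|^2$. The Bayes risk is $E|T|^2-E\Psi(v)$. It lies in $[0,L^2]$ and is nonincreasing in the sample size. Now
$$S=\int|c|^2/\bar f\,d\mu,\qquad I=\int|c|^2d\mu,$$
so $I/(1+\eta)\le S\le I/(1-\eta)$. Lemma 6.1 and (6.3) give the stated inequalities for the Bayes risks.

In each experiment, the estimates with values in the closed convex hull of $T(\mathcal F)$ form a convex, weakly compact subset of $L^2$ of a dominating probability. Each risk is convex and weakly lower semicontinuous on this set. By the minimax theorem of Fan (1953), $R$ is the supremum of the Bayes risks over finite priors. Taking this supremum proves the theorem. $\Box$

**Proof of Theorem 3.3.** Use the function $\Psi$ from the proof of Theorem 3.1, now with $k=2$ and $\kappa=1/\epsilon$. Then (6.4) still holds. Put
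$$\tilde c_a=c_a-\sum_bw_bc_b,\qquad \tilde J_a=J_a-\sum_bw_bJ_b.$$
Since $v$ and $v+J$ lie in $[0,1]^2$, we have $|\tilde J_a|\le2$. Condition A1 gives $|\tilde c_a(x)|\le\eta$. From the definitions,
$$\int\tilde J_aU\bar f\,d\nu=\tilde c_a(x),\qquad I(\pi)=\frac\kappa2\int\sum_aw_a|\tilde c_a|^2d\mu.\tag{6.6}$$

The change $J$ need not be small here, so we bound $D$ from below by duality. Define
$$\ell_a=\kappa\,\tilde c_a^\top U,\qquad \lambda_a=\ell_a\mathbf 1\{|\ell_a|\le\epsilon\},\qquad w_a'=w_a\Big(1+\lambda_a-\sum_bw_b\lambda_b\Big).$$
Then $w'$ is a probability vector. Since $(1+y)\log(1+y)-y\le(1+|y|)y^2/2$ for $|y|\le1$, Jensen's inequality gives
$$\begin{aligned}\kappa D(J)=\log\sum_aw_ae^{\kappa\tilde J_a}&\ge\kappa\sum_aw_a'\tilde J_a-\sum_aw_a'\log\frac{w_a'}{w_a}\\&\ge\kappa\sum_aw_a\lambda_a\tilde J_a-\frac{1+2\epsilon}2\sum_aw_a\lambda_a^2 .\end{aligned}$$

We have $|\ell_a-\lambda_a|\le|\ell_a|^3/\epsilon^2$. By (6.6), Condition A3 and $M\eta\le\epsilon^5$,
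$$\int\lambda_a\tilde J_a\bar f\,d\nu\ge\kappa|\tilde c_a|^2-2\epsilon^{-2}\kappa^3M|\tilde c_a|^3\ge(1-2\epsilon)\kappa|\tilde c_a|^2 .$$
By Condition A2,
$$\int\lambda_a^2\bar f\,d\nu\le(1+\eta)\kappa^2|\tilde c_a|^2.$$
Combining these bounds and integrating over $x$, we obtain
$$S(\pi)\ge\{2(1-2\epsilon)-(1+2\epsilon)(1+\eta)\}I(\pi)\ge(1-7\epsilon)I(\pi).$$
Since $(1-7\epsilon)e^{-\epsilon}\ge1-8\epsilon$, the result follows from Lemma 6.1, (6.3), (6.4) and Lemma 2.1 as before. $\Box$

**Proof of Theorem 3.4.** Constants denoted by $C'$ depend only on $\varphi_0$ and $M_6$. By taking $C$ large we may assume that $\eta$ is small and $n$ is large. Note that $e^{-n\epsilon'^2/3}\le3\epsilon'$ whenever $\epsilon'\ge n^{-1/3}$.

Replace $Y$ by $Y_*=(Y-g_0(X))/V_0(X)^{1/2}=g_*+V_*^{1/2}\xi$, and let $u(y)=(1,y,y^2-1)^\top$. Then
$$\int u\varphi_0\,dy=e_1:=(1,0,0)^\top,\qquad \int uu^\top\varphi_0\,dy=\Sigma.$$

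For part (I), take $\mu=\mu_0$, Lebesgue measure for $\nu$, and $U=\Sigma^{-1/2}u(Y_*)$. Then $m_P=\Sigma^{-1/2}m_\theta$ and $|m_\theta-e_1|\le C'\eta$. By A4, the first four conditional moments of $Y_*$ are within $C'\eta^{1/2}$ of those of $\varphi_0$, and the sixth is at most $C'$. Thus A1–A3 hold with $C'\eta^{1/2}$ in place of $\eta$ and with $M=C'$. Apply Theorem 3.3 with $\max(C'\eta^{1/10},n^{-1/3})$ in the role of its $\epsilon$.

For part (II), let $P_\theta$ give $(X,Y_*)$ the density
$$f_\theta(x,y)=1+\{m_\theta(x)-e_1\}^\top\Sigma^{-1}u(y)$$
with respect to $\mu_0(dx)\varphi_0(y)dy$. As $\varphi_0$ has compact support, $|f_\theta-1|\le C'\eta$. Moreover,
$$\int u(y)f_\theta(x,y)\varphi_0(y)\,dy=m_\theta(x).$$
So $f_\theta$ is a probability density whose design density, conditional mean and conditional variance are those prescribed by $\theta$.

The conditional moments of its standardized error, up to order six, are within $C'\eta$ of those of $\varphi_0$. Hence $P_\theta\in\mathcal P_\eta(\theta)$. Finally,
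$$\|f_\theta-f_{\theta'}\|_2^2=\int(m_\theta-m_{\theta'})^\top\Sigma^{-1}(m_\theta-m_{\theta'})\,d\mu_0 .$$
The Gaussian shift with drift $f_\theta$ is therefore $\mathcal H_t(\theta_0)$. Apply Theorem 3.1 with $k=2$ and with $\max(C'\eta^{1/2},n^{-1/3})$ in the role of its $\epsilon$. $\Box$

**Proof of Corollary 3.1.** For the left inequality, apply Theorem 3.4(II) at each centre to an arbitrary test of level $\alpha$.

For the right inequality, compute $\hat\theta$ from the first $n'$ observations. Let $\epsilon'$ be its largest failure probability, and let $\epsilon$ be the number in Theorem 3.4 for sample size $n-n'$. For each value $\theta_0$ of $\hat\theta$, choose a test in $\mathcal H_{(1-\epsilon)(n-n')}(\theta_0)$ that has level $\alpha-\epsilon-\epsilon'$ and is minimax up to $1/n$. Apply to the remaining observations the matching test given by Theorem 3.4(I).

Each error probability of the resulting test exceeds the corresponding Gaussian bound by at most $\epsilon+\epsilon'$. The claim follows with $\epsilon_n=\epsilon+\epsilon'+(n'+1)/n$. $\Box$

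**Proof of Theorem 3.5.** Like Brown and Zhang (1998), we use problems in which signs have to be guessed.

*Part (I).* Let $K=\lfloor e^{c/\eta}/2\rfloor$, and let $\mu$ be uniform on $\{1,\dots,K\}\times\{-1,1\}$. Take $f_\zeta(a,y)=1+\eta\zeta_ay$, with the uniform prior on $\zeta\in\{-1,1\}^K$. An action is a pair $(a,y)$, with gain one if $y=\zeta_a$ and zero otherwise. Thus $k=2K$. For a small constant $b$, put
$$\lambda=b^4/\eta,\qquad j=\lceil b/\eta\rceil,\qquad n=\lceil2K\lambda\rceil.$$
All limits in this part are taken as $\eta\to0$.

With probability tending to one, $n$ observations contain a Poisson sample of mean size $K\lambda$. In that sample the cells $a$ are independent. A given cell holds exactly $j$ points, all with $y=1$, with probability at least
$$e^{-\lambda}\{\lambda/(4j)\}^j=\exp\big[-\{b^4+b\log(4/b^3)+o(1)\}/\eta\big].$$
If $b^4+b\log(4/b^3)<c$, such a cell exists with probability tending to one. Its posterior odds for $\zeta_a=1$ are at least $e^{2b}$. Hence $\mathcal V(\mathcal E_n)\ge(1+\tanh b)/2-o(1)$.

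In $\mathcal G_{2n}$ a sufficient statistic consists of independent variables $Z_a\sim N(d\zeta_a,1)$, where $d^2=2n\eta^2/K\le5b^4\eta$. The posterior mean of $\zeta_a$ is $\tanh(dZ_a)$, so
$$2\mathcal V(\mathcal G_{2n})-1\le d\,E\max_a|Z_a|\le d^2+d\sqrt{2\log(2K)}\le\sqrt{10c}\,b^2+o(1).$$
For small $b$ the two values differ by at least $b/4$.

*Part (II).* Choose $\vartheta$ with $1/p<\vartheta<1/(2s)$. Put $N=\lfloor n^\vartheta\rfloor$, $K=N^p$ and $\rho^2=(\log\log n)/n$. For $\omega\in\{1,\dots,N\}^p$ and $\zeta=\pm1$, let
$$V=1+\zeta\rho\,\psi_\omega,\qquad \psi_\omega(x)=\sqrt2\cos(2\pi\omega^\top x).$$
The $\psi_\omega$ are orthonormal. Each $V$ is a single-index function, and its link minus one has $s$-Hölder norm $O(\rho N^s)=o(1)$. Take $\eta_n=\sqrt2\rho$ and the uniform prior on $(\omega,\zeta)$.

Round the coordinates of $X_i$ to multiples of $1/(nN)$, obtaining $X_i'$. Clip $Y_i^2-1$ to $[-n,n]$ and round it to a multiple of $1/n$, obtaining $U_i'$. Define
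$$\hat a_\omega=\operatorname{sign}\Big\{n^{-1}\sum_iU_i'\psi_\omega(X_i')\Big\},$$
with $\operatorname{sign}(0)=1$. The set $\mathcal A\subset\{-1,1\}^K$ of possible vectors $\hat a$ satisfies $\log|\mathcal A|=O(n\log n)$. Take $\mathcal A$ as the action set, with gain $(1+a_\omega\zeta)/2$.

Clipping occurs with probability $O(1/n)$, and rounding changes each average by $O_p(1/n)$. At the true $\omega$, the average is therefore $\zeta\rho+O_p(n^{-1/2})$, uniformly. Hence $\mathcal V(\mathcal E_n)\to1$.

In $\mathcal H_{Cn}(\theta_0)$ a sufficient statistic consists of $K$ independent unit normal variables $Z_\omega$. The one at the true frequency has mean $\zeta d$, where $d^2=O(\log\log n)$, and the others have mean zero. Let $E_0$ denote expectation when all means are zero. Then
$$2\mathcal V(\mathcal H_{Cn})-1=\frac1KE_0\max_{a\in\mathcal A}\sum_\omega a_\omega e^{-d^2/2}\sinh(dZ_\omega).$$
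Condition on the absolute values $|Z_\omega|$ and apply the maximal inequality for Rademacher sums. Since $E_0\sinh^2(dZ_\omega)\le e^{2d^2}/2$, the right side is at most
$$\{e^{d^2}\log|\mathcal A|/K\}^{1/2}.$$
This tends to zero because $\vartheta p>1$. The two values therefore differ by $1/2-o(1)$, and Lemma 2.1 gives the claim. $\Box$

**Proof of Corollary 4.1.** Here $\eta=O(\rho(\log n)^{\ell/2})\to0$, so Theorem 3.4 applies with the null parameter as centre. Since $\sqrt n\rho\|h-h_\ell\|_2\to0$, we may replace $h$ by $h_\ell$ in the Gaussian experiment at a vanishing cost in total variation.

We have $(\Sigma^{-1})_{33}=\tau^{-2}$ and $E\{h_\ell(b^\top X)h_\ell(b'^\top X)\}=(b^\top b')^\ell$. Comparing distances shows that $\mathcal H_{(1\pm\epsilon)n}$ is the spiked tensor model
$$\lambda(1+o(1))\sqrt p\;b^{\otimes\ell}+W,$$
where $W$ has independent standard normal entries and the null hypothesis is pure noise. By rotation invariance, the uniform prior on $b$ is least favourable.

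For even $\ell\ge6$, Jagannath, Lopatto and Miolane (2020) proved that the total variation distance between this mixture and pure noise tends to $0$ for $\lambda<\lambda_\ell$ and to $1$ for $\lambda>\lambda_\ell$. For $\ell=2$, the model is the spiked Wigner model with signal strength $\sqrt2\lambda$. The mixture is contiguous to the null below strength one, and the top eigenvalue gives a consistent test above it (see Perry et al. 2018).

The error probabilities are monotone in the signal strength, so the factor $1+o(1)$ is immaterial when $\lambda\ne\lambda_\ell$. The two parts of Theorem 3.4 transfer these conclusions to the sample. $\Box$
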